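\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\T{\mathbb T}\def\O{\mathcal O}\def\X{\mathcal X}\def\m{\mathfrak m}
\def\hO{\widehat{\mathcal O}}\def\Spec{\operatorname{Spec}}
\def\iy{\infty}\def\ot{\otimes}\def\pd{\partial}\def\ls{\lesssim}
\def\al{\alpha}\def\be{\beta}\def\de{\delta}\def\ep{\varepsilon}
\def\th{\theta}\def\vt{\vartheta}\def\ze{\zeta}\def\si{\sigma}
\def\La{\Lambda}\def\De{\Delta}\def\Ga{\Gamma}\def\Si{\Sigma}
\def\an#1{\langle #1\rangle}
\begin{document}
\title{$K$-regularity of rings of smooth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
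\maketitle

\begin{abstract}
The smooth functions on a manifold $X$ form a commutative ring $C^\iy(X)$
which is far from noetherian. We prove that, in every dimension, this ring is
nevertheless {\it $K$-regular\/}: its algebraic $K$-groups, in all degrees, are
unchanged by adjoining polynomial variables. We also show that its Hochschild
homology as a discrete $\Q$-algebra is given by K\"ahler differentials, and
that these satisfy cdh descent.

For continuous functions such results are due to Rosenberg,
Friedlander--Walker and Corti\~nas--Thom. The smooth case needs different
methods. We show that complexes of $C^\iy$-modules are detected by valuation
rings, construct approximate roots of smooth functions, and use them to
compare $C^\iy(X)$ near each valuation with a Tate algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

Suppose $X$ is a manifold, second countable and without boundary. In geometry
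the ring $C^\iy(X)$ of smooth real functions plays the part of the coordinate
ring of a nonsingular variety. As an abstract ring it looks quite different:
if $\dim X>0$ it has zero divisors in every local ring at a point, and it is
not noetherian. One can ask which properties of regular rings it has all the
same.

A basic test comes from algebraic $K$-theory. A ring $R$ is {\it $K$-regular\/}
if $K_i(R)\to K_i(R[x_1,\ldots,x_k])$ is an isomorphism for all $i\in\Z$ and
$k\ge0$. Regular noetherian rings are $K$-regular, and for algebras of finite
type in characteristic zero the converse holds \cite{CHW}. We prove:

\begin{thm}\label{main}
Let\/ $X$ be a manifold of any dimension, and\/ $R$ a smooth\/
$C^\iy(X)$-algebra, or a localization of one. For example, $R$ could be
$C^\iy(X)$, or $C^\iy(X,\C)$, or a ring of germs of smooth functions. Then:

{\bf(a)} $R$ is $K$-regular. Hence $K(R)\simeq KH(R)$.

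{\bf(b)} For all\/ $p\ge0$ we have
$HH_p(R/\Q)\cong\Omega^p_{R/\Q}\cong H^0_{\rm cdh}(R,\Omega^p)$, and\/
$H^q_{\rm cdh}(R,\Omega^p)=0$ for $q>0$.
\end{thm}

No topology on $R$ is used here. Degrees 0 and 1 of (a) give:

\begin{cor}
Every finitely generated projective $C^\iy(X)[x_1,\ldots,x_k]$-module is stably
isomorphic to one coming from a vector bundle on $X$. Every invertible matrix
over this ring which is the identity at\/ $x=0$ is stably a product of
elementary matrices.
\end{cor}

For continuous functions on a compact Hausdorff space, $K$-regularity was
discovered by Rosenberg \cite{Ros} and established by Friedlander and Walker
\cite{FW} and Corti\~nas and Thom \cite{CT2}, who also proved the
Hochschild--Kostant--Rosenberg formula. Aoki \cite{Aoki} extended it to real
and nonarchimedean coefficients, and Bouis \cite{Bou} gave a motivic version.
There are also results for locally convex algebras stabilized by operator
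ideals \cite{CT1}. These proofs do not carry over to $C^\iy(X)$. Those for
continuous functions lift a map into a singular variety through a resolution,
after cutting its domain into closed pieces, and this destroys smoothness.

The only part of Theorem \ref{main} we know in the literature for $\dim X>0$
is the seminormality of $C^\iy(X)$. This is essentially the theorem of Joris
\cite{Jor} that a function $f$ is smooth if $f^2$ and $f^3$ are, and
corresponds to the equation $R=H^0_{\rm cdh}(R,\O)$ in (b).

Section \ref{s2} recalls from \cite{CHW,CHWW} a complex $F(R)$ whose vanishing
gives Theorem \ref{main}, and proves three invariance properties of it. Section
\ref{s3} shows that it suffices to prove $F(A)\ot_AV=0$ for valuation rings $V$
over $A=C^\iy(\T^n)$. Section \ref{s4} constructs approximate roots of smooth
functions. In \S\ref{s5} we attach to each $A\to V$ a polydisc, and find in it
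a subdisc on which all functions have constant valuation. Section \ref{s6}
studies neighbourhoods of a valuation which can be defined using denominators
dividing a bounded power of a given $t\in V$. In \S\ref{s7} we find such a
neighbourhood on which $A$ maps through a Tate algebra over a valuation ring.
It follows that $F(A)\ot_AV/t^N$ is killed, in each degree, by a power of $t$
independent of $N$ and $t$, and this forces $F(A)=0$.

Several ideas are borrowed. Section \ref{s3} is a form of the descendability
of Mathew \cite{Mat} and Bhatt--Scholze \cite{BS}, and its use of cohomology on
blow-ups resembles the derived Brian\c con--Skoda theorem of \cite{MMRS}.
Section \ref{s4} is a smooth version of Demailly's approximation theorem
\cite{Dem1}, and rests on Fefferman's finiteness principle \cite{Fef,FIL}. The
alternative between analytic discs and roots in \S\ref{s5} is modelled on
Hoffman's study of $H^\iy$ \cite{Hof}. We use derived blow-ups as in
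\cite{KST}, and neglect small torsion as in almost ring theory \cite{GR}.

\section{The obstruction to $K$-regularity}\label{s2}

All rings are commutative $\Q$-algebras. Complexes are indexed homologically,
tensor products are derived, and $M/a$ is the cone of multiplication by $a$ on
$M$. We say that $a$ {\it kills\/} $M$ if it annihilates every $H_j(M)$.

\subsection{The complex $F(R)$}

\begin{dfn}
Write $HH(R)$ for the Hochschild complex over $\Q$, and $D(R)$ for its
cdh-fibrant version. Thus
$D(R)=\bigoplus_pR\Ga_{\rm cdh}(R,\Omega^p)[p]$ if $R$ is of finite type, and
$D$ is extended to all rings by filtered colimits. For a connective commutative
dg algebra $R$ put $D(R)=D(H_0R)$. Define $F(R)$ to be the fibre of
$HH(R)\to D(R)$. It is a complex of $R$-modules.
\end{dfn}

We use the following facts from \cite[\S\S1--2]{CHW} and
\cite[\S\S3--4]{CHWW}.
\begin{itemize}
\item[(F1)] $F$ commutes with filtered colimits, and vanishes on smooth
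$\Q$-algebras. A valuation ring $V$ is a filtered union of these \cite{Zar}, so
$F(V[x_1,\ldots,x_k])=0$.
\item[(F2)] $F(R[x])\cong F(R)\ot_\Q HH(\Q[x])$, and $F(R')\cong F(R)\ot_RR'$
if $R'$ is a localization of $R$ or is \'etale over $R$. (For \'etale maps use
\cite{WG} for $HH$, and the induction proving \cite[Lem.~2.8]{CHW} for $D$.)
\item[(F3)] $D$ defines a quasicoherent complex on any scheme. If
$Y\subseteq\mathbb P^l_R$ is closed and maps isomorphically to $\Spec R$ where
$b\ne0$, the cone of $D(R)\to D(Y)$ is that of $D(R/(b))\to D(Y\cap\{b=0\})$.
This is cdh descent, extended by noetherian approximation.
\item[(F4)] The fibre of $K\to KH$ is naturally $F_{HC}[1]$, where $F_{HC}$ is
the analogue of $F$ for cyclic homology. Also
$NK_{i+1}(R)\cong H_i(F(R))\ot_\Q x\Q[x]$, and $F(R)=0$ implies the conclusions
of Theorem \ref{main}(b).
\end{itemize}
By (F2) and (F4), Theorem \ref{main} follows once $F(C^\iy(X))=0$. Now $X$ is a
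smooth retract of a tubular neighbourhood $U$ in some torus $\T^n=\R^n/\Z^n$,
and $C^\iy(U)$ is a localization of $C^\iy(\T^n)$ by \cite[Lem.~V.6.1]{Tou}. So
it is enough to prove:

\begin{thm}\label{torus}
Write $A_n=C^\iy(\T^n)$. Then $F(A_n)=0$ for all\/ $n\ge1$.
\end{thm}

\subsection{Three invariance properties}

Here $R$ is a connective commutative dg algebra. For $a,b\in H_0R$ write
$R\an{a/b}$ for the dg algebra $R[\xi]/(b\xi-a)$, a Koszul complex of length
one.

\begin{lem}\label{step}
If\/ $R'=R\an{a/b}$ then $b^4$ kills the cone of\/ $F(R)\ot_RR'\to F(R')$.
\end{lem}

\begin{proof}
We have $HH(R)\ot_RR'=HH(R',R'\ot_RR')$ and $R'\ot_RR'=R'[u]/bu$, where
$u=\xi\ot1-1\ot\xi$. The fibre of $R'[u]/bu\to R'$ is $R'[u]/b$, on which $b$
is null-homotopic as a bimodule map. So $b$ kills the cone for $HH$.

For $D$ we may take $R=H_0R$. Let $Y=\{bX_1=aX_0\}\subset\mathbb P^1_R$, and
let $j:\Spec H_0R'\to Y$ be the open set $X_0\ne0$. By (F3), $b$ kills the cone
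of $D(R)\ot_RR'\to D(Y)\ot_RR'$. On each of the two standard charts of $Y$ we
have $(b,a)=e\cdot(X_0,X_1)$ for a function $e$, and
$\O_Y\ot_RR'\to j_*j^*\O_Y$ is the map $\O_Y[\xi]/e\ell\to\O_Y[\xi]/\ell$ with
$\ell=X_0\xi-X_1$. Its fibre is $\O_Y[\xi]/e$, on which $b$ is null-homotopic.
Tensoring with $D$ and taking cohomology, we see that $b^2$ kills the cone of
$D(Y)\ot_RR'\to D(R')$.
\end{proof}

\begin{lem}\label{isog}
Suppose $R$ has homology only in degrees $\le c$, that\/ $R'$ is an ordinary
ring in which\/ $t\in H_0R$ is a non-zero-divisor, and that\/ $t^c$ kills the
cone $I$ of\/ $R\to R'$. Then $t^{c(c+2)}$ kills $M\ot I$ for every complex
$M$, and\/ $H_j$ of the cone of\/ $F(R)\to F(R')$ is killed by a power of\/ $t$
depending only on $c,j$.
\end{lem}

\begin{proof}
The first part follows from the Postnikov filtration of $I$. It deals with
$HH(R)\to HH(R',R'\ot_RR')$. The fibre $J\cong I\ot_RR'$ of $R'\ot_RR'\to R'$
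is connective and killed by $t^{c(c+2)}$, so $H_j(HH(R',J))$ is killed by the
$(j+1)^{\rm th}$ power of this. This proves the claim for $HH$.

For $D$, passing to a colimit, we may assume that $R=H_0R$ and that $R'$ is
generated by $h_1,\ldots,h_l$. Let $Y$ be the schematic closure of
$j:\Spec R'\to\mathbb P^l_R$. By (F3), $t$ kills the cone of $D(R)\to D(Y)$. On
the $i^{\rm th}$ chart $j_*j^*\O_Y=\O_Y[h_i]$, and $t^ch_i^k$ comes from $R$
for all $k$. So $\O_Y\to j_*j^*\O_Y$ is injective with cokernel killed by
$t^c$, and $t^c$ kills the cone of $D(Y)\to D(R')$.
\end{proof}

\begin{lem}\label{compl}
Let\/ $R\to R'$ be a map of ordinary rings, and\/ $t$ a non-zero-divisor in
both, with\/ $R/t\cong R'/t$. Then $F(R)/t^N\cong F(R')/t^N$ for all\/ $N$.
\end{lem}

\begin{proof}
$K$-theory with supports on $t=0$ is the same for $R$ and $R'$
\cite[Th.~7.1]{TT}. This applies also to polynomial rings over $R,R'$, and
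hence to $KH$. By (F4) the same holds for $F_{HC}$, and so for $F$, the fibre
of $F_{HC}\to F_{HC}[2]$. Thus the cone of $F(R)\to F(R')$ is unchanged by
inverting $t$.
\end{proof}

\section{Smooth functions and valuation rings}\label{s3}

For $a\in A_n$, $x\in\T^n$ and $z\in\C^n$ put
$T^m_xa(z)=\sum_{|\al|<m}\pd^\al a(x)z^\al/\al!$. We write $\ls$ for inequality
up to a constant which may depend on the given functions and on orders such as
$m$, but not on points or scales.

A {\it valuation\/} on a ring is a map $v$ to $[0,\iy]$ induced by a morphism
to a valuation ring $V$ with real value group. We write $v$ for the valuation
of $V$ too, and $\m$ for its maximal ideal. On a tuple, or a convergent power
series, $v$ means the minimum over the entries or coefficients.

\subsection{Detection by valuation rings}

\begin{dfn}
Let $\Si_0$ be the set of $(x,\rho)$ with $\rho=2^{-k}\le\frac14$ and
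$x\in\rho\Z^n/\Z^n$. For each $\rho$ choose a partition of unity
$\chi_{x,\rho}$, supported in the cubes of side $2\rho$ about $x$, with
$|\pd^\al\chi_{x,\rho}|\ls\rho^{-|\al|}$. Let $\Si_1$ be the set of pairs
$((x,\rho),(x',\rho/2))$ whose cubes meet. Regard $x,\rho$ as functions on
$\Si_i$. Then
$L^i_m=\ell^\iy(\Si_i,\C)[\ze_1,\ldots,\ze_n]/\rho^m$ is an $A_n$-algebra by
$a\mapsto T^m_xa(\rho\ze)$.

A local ring $O$ of $\ell^\iy(\Si_i,\C)$ is the valuation ring of finite
elements in an ultrapower ${}^*\C$. If $W\subset{}^*\C(\ze)$ is a valuation
ring containing $O[\ze]$ in which $\rho$ is not a unit, then
$\hat W=\lim W/\rho^m$ is a valuation ring and an $A_n$-algebra. Let $S$ be the
product of all these $\hat W$. A {\it test ring\/} is a valuation ring with an
$S$-algebra structure.
\end{dfn}

\begin{thm}\label{detect}
Let\/ $P$ be a complex of\/ $A_n$-modules, $b\in A_n$, and\/ $y\in H_j(P)$.
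Suppose that for every test ring $W$, the class $y$ dies in $H_j(P\ot W)$,
and\/ $b$ annihilates $H_k(P\ot W)$ for all\/ $k>j$. Then $b^{4n+4}y=0$.
\end{thm}

\begin{proof}
{\it Step 1.} We construct perfect complexes $P_0\to P_1\to\cdots$ mapping to
$P\xrightarrow{b}P\xrightarrow{b}\cdots$, and a lift $y_0\in H_j(P_0)$ of $y$,
such that for all test rings $W$ the class $y_0$ dies in $P_0\ot W$, and
$H_k(P_i\ot W)\to H_k(P_{i+1}\ot W)$ is zero for $k>j$.

It suffices to consider $W$ of cardinality at most that of $S$. The local rings
of a product $S'$ of test rings are test rings, so the hypotheses hold for $S'$
too. Given $P_i$ and $k>j$, let $S'$ have one factor $W$ for each class in each
$H_k(P_i\ot W)$. These form a single class in $H_k(P_i\ot S')$, which $b$ sends
to zero in $H_k(P\ot S')$. As $P$ is a filtered colimit of perfect complexes,
this happens at a finite stage. Only finitely many $k$ matter, so we get
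$P_{i+1}$. We find $P_0$ in the same way. Write $y_i$ for the image of $y_0$ in
$H_j(P_i)$. We must show that $y_{4n+4}=0$.

\smallskip
{\it Step 2.} Given $i,m$ and $k>j$, there exists $m'$ such that
\begin{equation}\label{unif}
H_k(P_i\ot\hat W/\rho^{m'})\to H_k(P_{i+1}\ot\hat W/\rho^m)
\quad\text{is zero for all $\hat W$.}
\end{equation}
Otherwise choose a counterexample $\hat W_{m'}$ for each $m'$, and let $W$ be
their ultraproduct modulo the prime ideal $\bigcap_l(\rho^l)$. This is a test
ring. The offending cycles give a cycle in $P_i\ot W$, which bounds in
$P_{i+1}\ot W$. Reducing modulo $\rho^m$ gives a contradiction.

\smallskip
{\it Step 3.} Say a tower of complexes $N_m$, with compatible maps
$A_n\to N_m$, has {\it index\/} $e$ if $y_e$ dies in each $P_e\ot N_m$, and for
all $i,m$ and $k>j$ the map $H_k(P_i\ot N_{m'})\to H_k(P_{i+e}\ot N_m)$ is zero
for some $m'$. We claim that $L^0_m,L^1_m$ have index $n+1$.

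We may localize to $O[\ze]/\rho^m$. Let $\mathcal Y$ be the Riemann--Zariski
space of all valuation rings $O[\ze]\subseteq W\subseteq{}^*\C(\ze)$. Then
$R\Ga(\mathcal Y,\O)=O[\ze]$, since $O$ is a union of smooth $\Q$-algebras, and
for these we can compute on smooth models by resolution of singularities. Also
$\mathcal Y$ is a limit of blow-ups of $\mathbb A^n_O$. These are flat over
$O$, so their fibres have dimension $\le n$, and their quasicoherent sheaves
have no cohomology above degree $n$ \cite{Sta}. Hence
$H_k(P_i\ot O[\ze]/\rho^m)$ has a natural filtration whose $p^{\rm th}$ piece,
for $0\le p\le n$, is a subquotient of
$H^p(\mathcal Y,\mathcal H_{k+p}(P_i\ot\O/\rho^m))$. The class $y_0$ vanishes
in the piece $p=0$. By \eqref{unif}, each map $P_i\to P_{i+1}$ raises the
filtration on the pieces with $k+p>j$, with $m'$ independent of $O$. The claim
follows.

\smallskip
{\it Step 4.} Regard $c\in L^0_m$ as a family of polynomials $c_{x,\rho}$ in
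$x+\rho\ze$. The differences $c_{x',\rho/2}-c_{x,\rho}$ define an $A_n$-linear
map $L^0_m\to L^1_m$. Let $N_m$ be this two-term complex, in degrees $0,-1$. It
has index $2n+2$, and Taylor polynomials give a map $C^m(\T^n)\to N_m$.

Let $M_m$ be the module of families $(f_\rho)$ in $A_n$ such that for some $K$
we have $\sup|\pd^\al f_\rho|\ls\rho^{-K-|\al|}$ for all $\al$, modulo those
with $\sup|\pd^\al f_\rho|\ls\rho^{m-|\al|}$ for all $\al$. The map
$d:(f_\rho)\mapsto(f_{\rho/2}-f_\rho)$ on $M_m$ is surjective, by taking
partial sums. Its kernel maps to $C^{m-1}(\T^n)$ by $\lim_{\rho\to0}$. The real
parts of $\sum_x\chi_{x,\rho}c_{x,\rho}$ and
$\sum_{x,x'}\chi_{x,\rho}\chi_{x',\rho/2}c_{x,x',\rho}$ define an $A_n$-linear
chain map from $N_m$ to $d:M_m\to M_m$. So the inclusion
$C^m(\T^n)\to C^{m-1}(\T^n)$ factors through $N_m$ in the derived category, and
the tower $C^m(\T^n)$ has index $2n+2$.

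These are Banach spaces with dense inclusions, so $A_n=R\lim C^m(\T^n)$.
Therefore $y_{2n+2}$ lies in $\lim^1H_{j+1}(P_{2n+2}\ot C^m(\T^n))$, and this
group maps to zero after $2n+2$ more steps.
\end{proof}

\subsection{From inequalities to valuations}

\begin{cor}\label{crit}
Let\/ $a\in A_n$, and\/ $g$ be a finite tuple in $A_n$. Suppose there exists
$K\ge0$ such that for every $m$,
\[
\rho^K|T^m_xa(z)|\ls|T^m_xg(z)|+\rho^m\quad
\text{for $(x,\rho)\in\Si_0$ and\/ $|z|\le2n\rho$.}
\]
Then $v(a)\ge v(g)$ for every valuation $v$ on $A_n$.
\end{cor}

\begin{proof}
Fix $q\ge1$, and put $a'=a^{q+1}$ and $g'=(g_i^q)$. It suffices to prove
$v(a')\ge v(g')$. We first show that for all $m$, all $x\in\T^n$ and all small
$z$,
\begin{equation}\label{dom}
|T^m_xa'(z)|\ls|T^m_xg'(z)|+|z|^m.
\end{equation}
Take $l\ge\max(m,Kq)$ and $m_1\ge l+K$, and put $B=|T_x^{m_1}a(z)|$. For a
small constant $\ep$, round $\max(|z|,\ep B^{1/l})$ up to a dyadic number
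$\rho$. Moving $x$ to the nearest point of $\rho\Z^n$ gives
$\rho^KB\ls|T_x^{m_1}g(z)|+\rho^{m_1}$. Either $|z|\ge\ep B^{1/l}$, so that
$B\ls|z|^l$; or the last term can be absorbed on the left, so that
$B^{1+K/l}\ls|T_x^{m_1}g(z)|$. Both cases give \eqref{dom}.

Next, $a'\in g'\hat W$ for each $\hat W$. Otherwise, for large $m$ the point
$z=\rho\ze$ of $W^n$ has $z$, $T^m_xg'(z)/T^m_xa'(z)$ and $z_i^m/T^m_xa'(z)$ in
the maximal ideal of $W$. The field ${}^*\C$ is algebraically closed, and is
nontrivially valued by $W\cap{}^*\C\supseteq O$. By model completeness
\cite{Rob} there is such a point $z$ in ${}^*\C^n$. All the listed quantities
are then infinitesimal, contradicting \eqref{dom}. Hence $a'\in g'S$.

Let $P$ be the Koszul complex on the elements $g'_i-a's_i$ over the ring
$A_n[s_1,s_2,\ldots]/(s_1^N,s_2^N,\ldots)$, with one $s_i$ for each $g_i$. Over
a test ring $a'=\sum u_ig_i'$, and $1-\sum u_is_i$ is a unit, so $a'$ lies in
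the ideal of the $g'_i-a's_i$ and kills the complex. By Theorem \ref{detect},
$(a')^{4n+5}=0$ in $H_0(P)$. If $v(a')<v(g')$, substitute $s_i=g'_i/a'\in\m$
and let $N\to\iy$. This gives $v(a')=\iy$, a contradiction.
\end{proof}

\begin{prop}\label{random}
Let\/ $\be=(\be_i)$ be a sequence in $A_n$ with\/ $\sum_i\|\be_i\|_{C^m}<\iy$
for all\/ $m$. Put\/ $b_\nu=\sum_i\gamma_{\nu i}\be_i$ for $1\le\nu\le4n+2$,
where the $\gamma_{\nu i}$ are independent real standard Gaussians. Then almost
surely, for every $m$,
\[
\rho^{n+1}\|T^m_x\be(z)\|_{\ell^2}\ls|T^m_xb(z)|\quad
\text{for $(x,\rho)\in\Si_0$ and\/ $z\in\C^n$.}
\]
In particular, every finite tuple $\be$ has $4n+2$ real linear combinations $b$
with\/ $v(b)=v(\be)$ for all valuations $v$.
\end{prop}

\begin{proof}
Fix $m,x$. The vectors $T^m_x\be(z)$ lie in the complexification of a real
subspace of $\ell^2$ of bounded dimension, on which $\gamma$ is a standard
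Gaussian matrix. Their unit vectors form a semialgebraic set of dimension
$\le2n$ and bounded complexity. It is covered by $\ls\kappa^{-2n}$ balls of
radius $\kappa$ centred in it \cite[Cor.~5.7]{YC}. If $|\gamma e|\le\kappa$ at
one of its points $e$, then either $\|\gamma\|>\kappa^{-1/2}$, or
$|\gamma e'|\le2\kappa^{1/2}$ at one of the centres $e'$. This has probability
$\ls\kappa+\kappa^{-2n}\kappa^{2n+1}$. Take $\kappa=\rho^{n+1}$, which is
summable over $\Si_0$, and apply the Borel--Cantelli lemma. The last part
follows from Corollary \ref{crit}.
\end{proof}

\section{Approximate roots of smooth functions}\label{s4}

\subsection{Weighted spaces of smooth functions}

\begin{dfn}
Fix $h\in A_n$ and $0<\th_*<\th^*\le1$. All exponents $\th$ will lie in
$[\th_*,\th^*]$. For $x\in\R^n$, $l\ge1$ and $m=\lceil(l+n)/\th_*\rceil$, and a
polynomial $P$ in $y\in\C^n$, put
\[
\omega_{x,l,\th}(y)=|T^m_xh(y-x)|^{2\th}+|y-x|^{2l+2n-1},\qquad
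\|P\|^2_{x,l,\th}=\int_{|y-x|<1}\frac{|P|^2}{\omega_{x,l,\th}}.
\]
Write $J^l_xb(y)=T^l_xb(y-x)$. Let $E(l,\th)$ be the Banach space of real
$b\in C^{l-1,1}(\T^n)$ with
$\|b\|_{C^{l-1,1}}+\sup_x\|J^l_xb\|_{x,l,\th}<\iy$, and let
$E=\bigcap_lE(l,\th_*)$, a Fr\'echet space contained in $A_n$.
\end{dfn}

Increasing $m$ changes $\omega$ by a bounded factor, and increasing $l$ or
$\th$ decreases it up to a constant. It is invariant under $y\mapsto\bar y$,
and $|y-x|^{2l}/\omega$ has bounded integral. We also have:
\begin{itemize}
\item[(W)] Let $P,Q$ have degree $<l$, with $\|P\|_{x,l,\th}\le1$,
$|\pd^\al P(x)|\le\de^{l-|\al|}$ and $|\pd^\al Q(x)|\le\de^{-|\al|}$ for
$|\al|<l$, where $0<\de\le1$. Then $\|J^l_x(PQ)\|_{x,l,\th}\ls1$.
\end{itemize}
Indeed $|J^l_x(PQ)(y)|\ls|P(y)|+|y-x|^l$, as one checks separately for
$|y-x|\le\de$ and $|y-x|\ge\de$. In particular $E(l,\th)$ is an $A_n$-module.

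\begin{thm}\label{ext}
For each\/ $l$ there are $L\ge l$ and a bounded set\/ $\mathcal B_l\subset E$
such that, whenever $P$ is a real polynomial of degree $<L$ with\/
$\|P\|_{x,L,\th^*}\le1$, there exists $b\in\mathcal B_l$ with\/
$J^l_xb=J^l_xP$.
\end{thm}

We first move $P$ from one point to another.

\begin{lem}\label{two}
Let\/ $\th'<\th$ and\/ $l'\ge L\ge4(l+n)/(\th-\th')$. If\/ $|x-x'|\le1$ and\/
$P$ is real of degree $<L$ with\/ $\|P\|_{x,L,\th}\le1$, there is a real\/ $P'$
of degree $<l'$ with
\[
\|P'\|_{x',l',\th'}\ls1,\qquad
|\pd^\al(P-P')(x')|\ls|x-x'|^{l-|\al|}\quad\text{for $|\al|<l$.}
\]
\end{lem}

\begin{proof}
Put $\de=|x-x'|$. If $\de=0$, use small $\de>0$ below and pass to a limit. Work
on the unit ball about $x'$. Let $f$ be the Taylor polynomial of $h$ in
$\omega_{x',l',\th'}$, and put $\eta=\th-\th'$,
$\nu=(|y-x'|^2+\de^2)^{L/2\th}$ and $\chi=|f|^2/(|f|^2+\nu)$. By Taylor's
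theorem $\int|P|^2(|f|^2+\nu)^{-\th}\ls1$.

If $f=0$ put $G=0$. Otherwise use the plurisubharmonic weight
\[
\varphi=\th'\log|f|^2+\tfrac\eta2\log\nu+\tfrac\eta2\log(|f|^2+\nu),\qquad
e^{-\varphi}=\chi^{-\th'}(1-\chi)^{-\eta/2}(|f|^2+\nu)^{-\th}.
\]
As $\log|f|^2$ and $\log\nu$ are plurisubharmonic,
$i\pd\chi\wedge\bar\pd\chi\le\chi(1-\chi)\,i\pd\bar\pd\log(|f|^2+\nu)$. So
H\"ormander's theorem \cite{Dem2} solves $\bar\pd u=P\bar\pd\chi$ with
\[
\int|u|^2e^{-\varphi}\le\frac2\eta\int|P|^2\chi(1-\chi)e^{-\varphi}\ls1.
\]
Then $G=\chi P-u$ is holomorphic, and $P-G=(1-\chi)P+u$. Hence
\[
\int|G|^2|f|^{-2\th'}\ls1,\qquad\int|P-G|^2\nu^{-\eta/2}\ls1.
\]
Since $\nu^{\eta/2}\ls\de^{2l+2n}$ on the ball of radius $\de$, Cauchy's
estimates give $|\pd^\al(P-G)(x')|\ls\de^{l-|\al|}$. Take $P'$ to be the real
part of $J^{l'}_{x'}G$, coefficient by coefficient.
\end{proof}

Next we use the finiteness principle of Fefferman, Israel and Luli
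\cite[Th.~7]{FIL}, which says the following. For each $l$ there is an integer
$k^\#=k^\#(l,n)$ with this property. Let $I\subset\R^n$ be finite, and for
$x\in I$ and $M>0$ let $\Ga(x,M)$ be convex sets of real polynomials of degree
$<l$, increasing in $M$. Suppose that
$J^l_x(Q_1^2P_1+Q_2^2P_2)\in\Ga(x,C_wM)$ whenever $P_1,P_2\in\Ga(x,M)$,
$0<\de\le1$, $J^l_x(Q_1^2+Q_2^2)=1$, and
$|\pd^\al(P_1-P_2)(x)|\le M\de^{l-|\al|}$, $|\pd^\al Q_i(x)|\le\de^{-|\al|}$
for $|\al|<l$. Suppose also that for any $k^\#$ points of $I$ there exists $b$
with $\|b\|_{C^l}\le M$ and $J^l_xb\in\Ga(x,M)$ at those points. Then there is
one $b$ which does this on all of $I$, with $M$ replaced by $C(l,n,C_w)M$.

\begin{lem}\label{fin}
Given $l$ and\/ $\th'<\th$ there is $L\ge l$ such that the following holds for
all\/ $l'\ge l$. If\/ $P$ is real of degree $<L$ with\/
$\|P\|_{x_0,L,\th}\le1$, then $J^l_{x_0}P=J^l_{x_0}b$ for some $b\in E(l',\th')$
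of norm $\ls1$.
\end{lem}

\begin{proof}
Put $\th''=\frac12(\th+\th')$ and $L=\lceil8(l+n)/(\th-\th')\rceil$. Let
$\eta=(\th''-\th')/k^\#(l',n)$, and take $L'\ge\max(L,4(l'+n)/\eta)$. Lemma
\ref{two} with $x=x'=x_0$ gives $P_0$ of degree $<L'$ with
$\|P_0\|_{x_0,L',\th''}\ls1$ and $J^l_{x_0}P_0=J^l_{x_0}P$.

Let $I\ni x_0$ be a finite subset of the ball of radius $\frac14$ about $x_0$.
Put $\Ga(x_0,M)=\{J^{l'}_{x_0}P_0\}$, and
$\Ga(x,M)=\{Q:\deg Q<l',\ \|Q\|_{x,l',\th'}\le M\}$ for $x\ne x_0$. The
convexity hypothesis follows from (W). Given $k^\#$ points, join them and $x_0$
by a tree of least total length. Transport $P_0$ along its edges by Lemma
\ref{two}, lowering the exponent by $\eta$ each time. We get polynomials $P_x$
with $\|P_x\|_{x,L',\th'}\ls1$. The edges of the path joining $x,x'$ have
length $\le|x-x'|$, so $|\pd^\al(P_x-P_{x'})(x')|\ls|x-x'|^{l'-|\al|}$ for
$|\al|<l'$. Whitney's extension theorem now verifies the other hypothesis.

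So we get a solution on $I$, with bounds independent of $I$. Let $I$ exhaust a
dense set, pass to a limit using the Arzel\`a--Ascoli theorem and Fatou's
lemma, and multiply by a cut-off function equal to 1 near $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
We first prove an approximation statement. Let $\th_*<\th'<\th$, and let $L$ be
given by Lemma \ref{fin} for $l+1$. Suppose $b\in E(L,\th)$ has norm $\ls1$,
and fix $x_0$, $l'>l$ and $\ep>0$. We claim there is $b'\in E(l',\th')$, of
norm bounded in terms of $l',\ep$, with $J^l_{x_0}b'=J^l_{x_0}b$ and
$\|b'-b\|_{E(l,\th_*)}\le\ep$.

Take a partition of unity $\chi_i$ at scale $\de$ about points $x_i$, with
$\chi_0=1$ near $x_0$. Lemma \ref{fin} gives $b_i\in E(l',\th')$ with
$J^{l+1}_{x_i}b_i=J^{l+1}_{x_i}b$, bounded independently of $\de$. Put
$b'=\sum\chi_ib_i$. On the support of $\chi_i$ we have
$|\pd^\al(b_i-b)|\ls\de^{l+1-|\al|}$ for $|\al|\le l+1$. So $b'-b\to0$ in $C^l$
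as $\de\to0$, and by (W) it stays bounded in $E(l+1,\th')$. But
$\omega_{x,l+1,\th'}^s\ls\omega_{x,l,\th_*}$ for some $s<1$. By H\"older's
inequality $b'-b\to0$ in $E(l,\th_*)$, proving the claim.

Now choose $\th^*>\th_1>\th_2>\cdots>\th_*$, and let $L_i$ be the integer $L$
of the claim for $l+i,\th_i,\th_{i+1}$. Lemma \ref{fin} gives
$b_1\in E(L_1,\th_1)$ with $J^l_xb_1=J^l_xP$. By the claim we find inductively
$b_{i+1}\in E(L_{i+1},\th_{i+1})$ with the same $J^l_x$, and
$\|b_{i+1}-b_i\|_{E(l+i,\th_*)}\le2^{-i}$. The limit lies in $E$, and all the
bounds are independent of $x,P$.
\end{proof}

\subsection{Roots along a subvariety}

Let $\phi:A_n\to V$ be a morphism to a complete valuation ring with real value
group. Each $f\in A_n$ has a series
$\hat f=\sum\phi(\pd^\al f)\ze^\al/\al!$ in $V[[\ze]]$. Write $V\an u$ for the
ring of convergent power series. If $\Phi\in(\m V\an u)^n$ we write
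$f\circ\Phi=\hat f(\Phi)\in V\an u$.

Given $c_1,\ldots,c_e\in\m$, Taylor expansion extends $\phi$ to $A_{n+e}$ with
$\sin2\pi x_{n+i}\mapsto c_i$. In this way Corollary \ref{crit} also applies to
functions depending polynomially on small parameters.

\begin{prop}\label{roots}
Let\/ $f,g_1,\ldots,g_r\in A_n$ with\/ $0\le r\le n$. Let\/ $k\ge1$ be an
integer, $0<\th<1/k$ be rational, and\/ $h=(g_1\cdots g_r)^kf$. There is a
finite tuple $b$ in $A_n$ such that for all\/ $\phi$ as above:

{\bf(a)} $v(b)+v(\det\Phi'(0))\ge\th\,v(h\circ\Phi)$ for all\/
$\Phi\in(\m V\an{u_1,\ldots,u_n})^n$ with\/ $\Phi(0)=0$.

{\bf(b)} If\/ $\phi(g)=0$ then $v(b)\le v(\De)+v(f)/k$ for each\/ $r\times r$
minor $\De$ of\/ $(\pd_jg_i)$. Here $\De=1$ if\/ $r=0$.
\end{prop}

\begin{proof}
Take $\th_*=\th<\th^*<1/k$. We show that (a) holds for every $b\in E$. By
approximation we may assume that $\Phi=\Phi_c$ is a polynomial map, with
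coefficients $c$. For complex $c$ the nondegenerate fibres of $\Phi_c$ have
boundedly many points. So for small $z,c$, the change of variables formula and
the mean value inequality give
\[
|T^l_xb(z)|\,|\det\Phi_c'(0)|\ls
\sup\nolimits_{|u|<1}|T^m_xh(z+\Phi_c(u))|^\th+(|z|+|c|)^l,
\]
for all $l$ and large $m$. Fix $m_1$, and let $h_\be\in A_n[c]$ be the
coefficients of the polynomial $\sum_{|\al|<m_1}\pd^\al h\,\Phi_c(u)^\al/\al!$
in $u$. For large $l$ the right hand side is
$\ls\max_\be|T^m_xh_\be(z,c)|^\th+|c|^{\th m_1}+|z|^l$. The resulting
inequality is trivial when $c$ is not small. Raise it to a power clearing the
denominator of $\th$, and apply Corollary \ref{crit}. This gives
$v(b)+v(\det\Phi'(0))\ge\th\min(v(h\circ\Phi),m_1v(c))$. Let $m_1\to\iy$.

For (b) we use the Ohsawa--Takegoshi theorem in the following form \cite{Dem2}.
Let $Y$ be a Stein manifold, $\varphi$ be plurisubharmonic, $\kappa<1$, and $s$
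be holomorphic with $|s|\le M$ and $ds\ne0$ on $Y'=\{s=0\}$. Then for each
holomorphic top form $\al$ on $Y'$ there is a holomorphic top form $\tilde\al$
on $Y$, equal to $ds\wedge\al$ along $Y'$, with
$\int_Y|\tilde\al|^2|s|^{-2\kappa}e^{-\varphi}\le
C(M,\kappa)\int_{Y'}|\al|^2e^{-\varphi}$.

Fix $l,x$, and take $L$ from Theorem \ref{ext} and $m$ large. In this paragraph
write $g,f$ for $T^m_xg,T^m_xf$, and $\De$ for the corresponding minor. Let
$|z'|<\frac12$, with $g(z')=0$ and $\De(z')f(z')\ne0$. Complete $g$ to an
$n$-tuple with Jacobian $\pm\De$ by adding coordinate functions centred at
$z'$. In the unit ball minus $\{\De=0\}$, extend a form supported at $z'$
successively along the zero sets of these $n$ functions, with $\kappa=k\th^*$.
The result extends across $\{\De=0\}$ as it is $L^2$. We obtain a holomorphic
function $G$ with
\[
\int|G|^2\,|(g_1\cdots g_r)^kf|^{-2\th^*}\ls1,\qquad
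|G(z')|=|\De(z')||f(z')|^{\th^*}.
\]
Theorem \ref{ext} applies to a fixed multiple of the real and imaginary parts
of the Taylor polynomial of $G$. Now let $z$ be a point with $|z|,|g(z)|$
small. Either $|\De(z)|\le|g(z)|^{1/4}$, or Newton's method gives a zero $z'$
of $g$ with $|z-z'|\ls|g(z)|^{3/4}$. In both cases, and so for all bounded $z$,
\begin{equation}\label{lower}
|T^l_x\De(z)|\,|T^l_xf(z)|^{1/k}\ls\sup_{b'\in\mathcal B_l}|T^l_xb'(z)|
+|T^l_xg(z)|^{1/4k}+|z|^{l/4k}.
\end{equation}

For each $l$ and $(x,\rho)\in\Si_0$, choose elements of $\mathcal B_l$ whose
images under $T^l_x$ form a basis of nearly maximal volume for the span of
$T^l_x\mathcal B_l$. They dominate the supremum in \eqref{lower} up to a
constant. Multiply them by $\ep_l\rho^{n+1}$, and list them all as a sequence
$\be$. If $\ep_l\to0$ fast enough, $\be$ is absolutely summable in $E$. So the
tuple $b$ in Proposition \ref{random} lies in $E$ almost surely, and the
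supremum in \eqref{lower} is $\ls\rho^{-2n-2}|T^l_xb(z)|$. Raising
\eqref{lower} to the power $4k$ and applying Corollary \ref{crit} gives
$4k\,v(\De)+4v(f)\ge\min(4k\,v(b),v(g))$, which proves (b).
\end{proof}

\section{Sheets in the polydisc of a valuation}\label{s5}

\subsection{Points, systems and discs}

For the rest of the paper fix $n\ge2$, and put $A=A_{n-1}$ and
$\La=A[t^q:q\in\Q_{\ge0}]$. The ring $\La$ has $n$ commuting derivations
$\pd_1,\ldots,\pd_{n-1}$ and $\pd_n=t\,d/dt$. It is the union of the rings
$A[\tau]$ for $\tau=t^{1/N}$, and we map $A[\tau]\to A_n$ by
$\tau\mapsto\sin2\pi x_n$.

\begin{dfn}
A {\it point\/} is a morphism $\phi:\La\to V$ with $v(t)=1$, where $V$ is a
complete valuation ring with real value group and algebraically closed fraction
field. Each $f\in\La$ gives a series $\hat f\in V[[\ze_1,\ldots,\ze_n]]$ as
before, a function on the open polydisc $\mathbb D=\m^n$. For $p\in\mathbb D$
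the {\it translate\/} $\phi_p:f\mapsto\hat f(p)$ is again a point.

A {\it system\/} $(g,\De)$ is a tuple $g_1,\ldots,g_r\in\La$ together with an
$r\times r$ minor $\De$ of $(\pd_jg_i)$. The $n-r$ coordinates not used in
$\De$ are called {\it free}. For each free $j$ there is a unique derivation
$\vt_j=\pd_j+\sum_im_{ij}\pd_i$ of $\La[1/\De]$ killing $g$, where $i$ runs
over the other coordinates. The $\vt_j$ commute.

A {\it disc of radius\/} $\de>0$ for $\phi$ and $(g,\De)$ is an element
$\Ga\in(\m V\an{x_1,\ldots,x_{n-r}})^n$ with free coordinates $t^\de x$, such
that $\Ga(0)=0$, $g\circ\Ga=0$ and $v(\De\circ\Ga)=v(\De)$.
\end{dfn}

\begin{prop}\label{discroots}
Given a system $(g,\De)$, an element\/ $f\in\La$, integers $M,k\ge1$ and\/
$\eta>0$, there is a finite tuple $b$ in the $t$-adic completion of\/ $\La$
such that for all points $\phi$ with\/ $\phi(g)=0$ and\/ $v(\De)\le M$:

{\bf(i)} $v(b)\le v(\De)+v(f)/k$.

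{\bf(ii)} $v(b)\ge v(\De)+\min(v(f\circ\Ga),M)/k-n\de-\eta$ for every disc
$\Ga$ of radius $\de$.
\end{prop}

\begin{proof}
Take $N$ large with $g,f\in A[\tau]$. Apply Proposition \ref{roots} in $A_n$,
and expand $b$ in powers of $\tau$. The derivations $\pd_n$ of $\La$ and $A_n$
differ by $\tau$ times a unit near $\tau=0$. So (b) gives (i), and (a) holds in
our present coordinates with an error of $1/N$.

Let $G$ be the $r\times r$ matrix with determinant $\De$. Define $\Phi(x,y)$ by
adding $t^M\operatorname{adj}(G\circ\Ga(x))\,y$ to the non-free coordinates of
$\Ga(x)$. Then $g\circ\Phi\equiv t^M(\De\circ\Ga)y$ modulo $t^{2M}$. Putting
$\mu=\min(v(f\circ\Ga),M)$, we get
\[
v(h\circ\Phi)\ge kr(M+v(\De))+\mu,\qquad
v(\det\Phi'(0))=(n-r)\de+rM+(r-1)v(\De).
\]
So (a) gives (ii) if $N$ is large and $\th$ is close to $1/k$.
\end{proof}

\subsection{Flags of sheets}

\begin{dfn}
Fix a point $\phi$. A {\it sheet\/} $Y\subseteq\mathbb D$ for a system
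$(g,\De)$ is the graph of a tuple of series in $V[[u]]$ over the whole open
polydisc of free coordinates $u$, such that $g=0$ on $Y$, and $v(\De)$ is
finite and constant on $Y$. For example, $\mathbb D$ is a sheet with $r=0$.

Let $B_Y$ be the ring of $f\in\La[1/t,1/\De]$ with $v(f)\ge0$ on $Y$. These
restrict to elements of $V[[u]]$, on which $\vt_j$ acts as $\pd/\pd u_j$. So
$B_Y$ is stable under the $\vt_j$, and contains the $m_{ij}$.

A sheet $Y'\subset Y$ is {\it cut from\/} $Y$ if there are
$e_1,\ldots,e_s\in B_Y$ with $s\ge1$, and an $s\times s$ minor $J$ of
$(\vt_je_i)$, such that $v(J)$ is constant and $\le\frac1{10}$ on $Y'$, and the
system $(g',\De')$ of $Y'$ is obtained by adding the numerators of the $e_i$ to
$g$, and the coordinates of $J$ to those of $\De$. Then on the zeros of $g'$,
the minor $\De'$ is $\pm J$ times powers of $t$ and $\De$.
\end{dfn}

\begin{prop}\label{flag}
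There are sheets $\mathbb D=Y_0\supset Y_1\supset\cdots\supset Y_l$ with\/
$l\le n$, each cut from the one before, such that every $f\in\La$ has constant
valuation on $Y_l$.
\end{prop}

We use Berkovich spaces \cite{Ber}, and these standard facts
\cite{BGR,Bos}. Let $W$ be a reduced affinoid over the fraction field of $V$.
Its reduction $\tilde W$ is a reduced variety of characteristic zero. The
points of $W$ over a smooth closed point of $\tilde W$ form an open polydisc,
with coordinates any lift of a regular system of parameters. The supremum of a
function on $W$ is its value at all points over some nonempty open set in
$\tilde W$. Closed embeddings of affinoids have finite reductions.

\begin{proof}
It is enough to show that if some $f\in\La$ has nonconstant valuation on a
sheet $Y$, then a sheet can be cut from $Y$. Identify $Y$ with the polydisc of
its free coordinates. Put $\ep_s=2^{s-n}/10$. An {\it $s$-datum\/} is a tuple
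$e_1,\ldots,e_s\in B_Y$ with a point $p\in Y$, such that $e(p)=0$ and some
$s\times s$ minor of $(\vt_je_i)$ has valuation $<\ep_s$ at $p$. Write $C$ for
the connected component of the analytic space $\{e=0\}$ through $p$.

\smallskip
{\it Claim. Let\/ $f\in B_Y$, where either $s=0$ or $f$ is such a minor.
Suppose $v(f)$ takes two different values on $C$, one of them $<\ep_s$. Then an
$(s+1)$-datum exists.}
\smallskip

Choose a rational $\si<\ep_s$ strictly between the two values. The image of $C$
under $f$ is connected, so it contains the Gauss point of valuation $\si$. Let
$x\in C$ map to this, and let $W$ be the part of $\{e=0,\ v(f)=\si\}$ in a
closed polydisc containing $x$. It is a smooth affinoid, on which the reduction
of $f/t^\si$ is not locally constant. By generic smoothness, $f/t^\si-c$
reduces to part of a regular system of parameters at some smooth point of
$\tilde W$, for some $c\in\Q$. So there is a map $\Psi:\m\to W$, given by
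series over $V$, with $(f/t^\si)\circ\Psi(T)=c+T$.

Put $e_{s+1}=f-ct^\si$. At $\Psi(0)$ it vanishes, and its derivative along the
integral vector $\Psi'(0)\in\ker de$ has valuation $\si$. Some $s\times s$
minor of $de$ has valuation $\le\si$ there. Hence some minor of
$(de,de_{s+1})$ has valuation $\le2\si<\ep_{s+1}$. This proves the claim.

Multiplying the given $f$ by a rational power of $t$, we can apply the claim
with $s=0$. So there is an $s$-datum with $s\ge1$. Take $s$ maximal, and let
$J$ be a minor of least valuation at $p$. By the claim, every minor has either
constant valuation on $C$, or valuation $\ge\ep_s$ throughout $C$. Thus $v(J)$
is constant on $C$, and is least among the minors at every point. So $C$ is
smooth, and the fields $\vt'_j$ of the new system have coefficients of
valuation $\ge0$ on $C$. If $\dim C=0$ take $Y'=\{p\}$.

Otherwise let $W=C\cap\{v(u-p)\ge\de\}$, for rational $\de>0$. We show that
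\begin{equation}\label{bern}
\inf\nolimits_Wv(\vt'_jf)\ge\inf\nolimits_Wv(f)-\de
\end{equation}
for all functions $f$ on $W$. It suffices to check this at the centres of the
polydiscs $\Psi:\m^{\dim C}\to W$ over general points of $\tilde W$. The
reduction of $(u-p)/t^\de$ is finite on $\tilde W$, and so is an immersion at
such points. Hence $\Psi'(0)$ is $t^\de$ times a matrix over $V$ which has full
rank modulo $\m$. Since the $\vt'_j$ have integral coefficients, its rows for
the new free coordinates form $t^\de$ times an invertible matrix over $V$. This
gives \eqref{bern}.

Iterate \eqref{bern} and let $\de\to0$. We find that all iterated
$\vt'$-derivatives of the coefficients of $\vt'_j$ lie in $V$ at $p$. So the
formal parametrization of $C$ at $p$ has coefficients in $V$. Its graph $Y'$ is
connected, so lies in $C$, and is a sheet cut from $Y$.
\end{proof}

\section{Neighbourhoods with small denominators}\label{s6}

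Let $\X$ be the compact Hausdorff space of valuations on $\La$ with $v(t)=1$,
with the topology of pointwise convergence. For $Z\subseteq\X$, let $\O(Z)$ be
the localization of $\La$ at all $f$ with $v(f)<\iy$ on $Z$. Let $\O^+(Z)$ be
the subring where $v\ge0$ on $Z$, and $\hO(Z)$ its $t$-adic completion. Suppose
$Z$ is closed. By approximation and compactness, an element of $\hO(Z)[1/t]$
lies in $\hO(Z)$ if $v\ge0$ on $Z$, is zero if $v=\iy$ on $Z$, and is
invertible if $v<\iy$ on $Z$.

In this section a {\it bounded\/} integer is one depending only on $n$, on the
integers called $c,e$, and on the homological degree $j$ if there is one.

\subsection{Charts}

\begin{dfn}
A {\it chart of cost\/} $c$ is a dg algebra $R$ obtained from $\La$ by at most
$c$ steps $R_{i+1}=R_i\an{a_i/b_i}$, localizing at $1+tH_0$ before and after
each step, such that every $b_i$ divides $t^c$ in $H_0R$. Its {\it domain\/}
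$U$ is the set of $v\in\X$ induced by a morphism from $R$ to a valuation ring.
\end{dfn}

\begin{prop}\label{chart}
We have $R[1/t]=\O(U)$, and a bounded power of\/ $t$ kills the cone of\/
$R\to\O^+(U)$. Hence a bounded power of\/ $t$ kills $H_j$ of the cone of\/
$F(\La)\ot_\La\O^+(U)\to F(\O^+(U))$.
\end{prop}

\begin{proof}
The $b_i$ are invertible in $R[1/t]$, so this is a localization of $\La$.
Suppose $f\in\La$ lies in a prime ideal $\mathfrak p$ of $R[1/t]$. As $1+tH_0R$
consists of units, $t$ is not a unit in the image of $H_0R$ in
$R[1/t]/\mathfrak p$. So this image maps to a rank one valuation ring in which
$t$ is a nonzero non-unit. This gives $v\in U$ with $v(f)=\iy$. Hence
$R[1/t]=\O(U)$.

Let $P$ be the cone of $R\to R[1/t]$. Everything is a filtered colimit of its
analogues over the rings $A[\tau]$, so we may replace $\La$ by $A[\tau]$. As
$P$ is $\tau$-power torsion, and $A[\tau]/\tau^N$ is a direct factor of
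$A_n/\tau^N$, the map $P\to P\ot_{A[\tau]}A_n$ is split injective. So we may
apply Theorem \ref{detect}.

Let $W$ be a valuation ring and $a,b\in W$. There is a map from $W\an{a/b}$ to
a localization of $W$, possibly zero, whose fibre is killed by $b$. Indeed, if
$(b,a)=d\cdot(x_0,x_1)\ne0$ with some $x_i=1$, use $W[\xi]/(x_0\xi-x_1)$; if
$a=b=0$ use the zero ring. Each later step of the chart at most doubles the
exponent needed to kill a complex. So for any valuation ring $W$ over $A[\tau]$
there is a map $R\ot W\to W'$ to a localization $W'$ of $W$, whose fibre is
killed by a bounded power of $t$.

The cone of $W'\to W'[1/t]$ has higher homology killed by $t$. If
$h\in\O^+(U)$ then $th$ maps into $W'$. This is clear if $t$ is zero or a unit
in $W'$. Otherwise the rank one subquotient of $W'$ at $t$ gives $v\in U$, and
$v(th)>0$. Hence a bounded power of $t$ kills $H_k(P\ot W)$ for $k>0$, and
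kills the class of $h$ in $H_0(P\ot W)$. By Theorem \ref{detect} the same holds
for $P$, with larger bounds. This proves the second statement.

By Lemma \ref{step} and (F2), a bounded power of $t$ kills the cone of
$F(\La)\ot R\to F(R)$. The last statement now follows from Lemma \ref{isog}.
\end{proof}

\begin{lem}\label{rat}
Let\/ $U$ be the domain of a chart of cost\/ $c$, and let\/
$h_0,\ldots,h_l\in\O^+(U)$ with\/ $h_l=t^e$. Then
$\{v\in U:v(h_0)\le v(h_i)\text{ for all\/ }i\}$ is the domain of a chart of
bounded cost, however large $l$ is.
\end{lem}

\begin{proof}
Clear denominators and apply Proposition \ref{random}. This replaces
$h_1,\ldots,h_{l-1}$ by $4n+2$ real linear combinations with the same minimal
valuation. By Proposition \ref{chart} there is a bounded $C$ such that the
$t^Ch_i$ lift to $H_0R$. Adjoin the $4n+3$ fractions $t^Ch_i/t^Ch_0$. Their
denominator then divides $t^{C+e}$.
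\end{proof}

\subsection{Closed sets of bounded cost}

\begin{dfn}
A closed set $Z\subseteq\X$ has {\it cost\/} $c$ if every neighbourhood of $Z$
contains the domain $U\supseteq Z$ of a chart of cost $c$. For example, $\X$
has cost 1. Given $w\in Z$, define the {\it refinement\/} of $Z$ at $w$ by
\[
Z'=\bigl\{v\in Z:\min(v(h),n+1)=\min(w(h),n+1)\text{ for all }h\in\hO(Z)\bigr\}.
\]
\end{dfn}

\begin{prop}\label{refine}
If\/ $Z$ has cost\/ $c$ then $Z'$ has bounded cost.
\end{prop}

\begin{proof}
It is enough to use $h\in\O^+(Z)$. Let $N$ be an open neighbourhood of $Z'$. By
compactness of $Z\setminus N$ there are finitely many conditions
\[
\text{(1)}\quad v(h_i)\ge s_i,\qquad\qquad\text{(2)}\quad v(h'_j)\le s'_j,
\]
with $h_i,h'_j\in\O^+(Z)$ and rational $s_i,s'_j\in[0,n+1]$, which hold on
$Z'$, and which together imply $v\in N$ for $v\in Z$. We may take each $s'_j$
as close to $w(h'_j)$ as we like. Choose rational $0\le s''_j\le w(h'_j)$ so
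that the numbers $\ep_j=s'_j-s''_j$ have sum $\le1$, and add the conditions
$v(h'_j)\ge s''_j$ to (1).

On a small neighbourhood of $Z$ these functions are defined and have valuation
$\ge-1$, and (1),(2) still imply $v\in N$. Take a domain $U\supseteq Z$ of cost
$c$ inside it. Conditions (1) say that $v(t^{n+2})\le v(t^{n+2-s_i}h_i)$, so by
Lemma \ref{rat} they define a domain $U_1$ of bounded cost. Put
$k_j=h'_j/t^{s''_j}\in\O^+(U_1)$ and $k=\prod_jk_j$. Conditions (2) say that
$v(k)\le v(t)$ and $v(k)\le v(t^{\ep_j}\prod_{i\ne j}k_i)$ for all $j$. Apply
Lemma \ref{rat} again.
\end{proof}

\begin{prop}\label{kernel}
If\/ $Z$ has cost\/ $c$, then for all\/ $N$ a bounded power of\/ $t$ kills the
kernel of\/ $H_j(F(\La)\ot_\La\hO(Z)/t^N)\to H_j(F(\hO(Z))/t^N)$.
\end{prop}

\begin{proof}
By Lemma \ref{compl} we may replace $\hO(Z)$ by $\O^+(Z)$. Let $R$ be the
colimit of $\O^+(Z_1)$ over all neighbourhoods $Z_1$ of $Z$. Then
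$t\O^+(Z)\subseteq R\subseteq\O^+(Z)$. By Lemma \ref{isog}, a bounded multiple
of a class in the kernel comes from the corresponding kernel for $R$. By (F1)
it comes from the kernel for some $\O^+(Z_1)$. Now map to $\O^+(U)$ for a
domain $Z\subseteq U\subseteq Z_1$ of cost $c$, and apply Proposition
\ref{chart}.
\end{proof}

\section{Proof of the main theorem}\label{s7}

\subsection{Projecting onto the smallest sheet}

Let $\phi$ be a point, and $Y_0\supset\cdots\supset Y_l$ be as in Proposition
\ref{flag}. Suppose for the moment that $0\in Y_l$. Let $w\in\X$ be the
valuation of $\phi$. For closed $Z\ni w$, write $\iota:\La\to\hO(Z)$ for the
natural map. Evaluation at $w$ is a morphism $\hO(Z)\to V$ extending $\phi$.
For $p\in(t^{1/2}\hO(Z))^n$ we have a translate
$\iota_p:f\mapsto\sum\iota(\pd^\al f)p^\al/\al!$.

\begin{prop}\label{proj}
There are a closed set\/ $Z\ni w$, of cost depending only on $n$, and\/
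$p\in(t^{1/2}\hO(Z))^n$ vanishing at\/ $w$, such that\/ $\psi=\iota_p$
satisfies $v\circ\psi=w$ for all\/ $v\in Z$.
\end{prop}

\begin{proof}
Let $(g,\De)$ be the system of $Y_i$. Consider these conditions on $Z$ and
$\psi=\iota_p$, where $p$ is as in the statement:
\begin{itemize}
\item[(A$_i$)] $\psi(g)=0$, and for all $v\in Z$ we have $v(\psi\De)=w(\De)$,
and the point obtained by evaluating $\psi$ at $v$ has a disc of radius
$\frac12$ for $(g,\De)$.
\item[(B$_i$)] (A$_i$) holds, and $v(\psi f)\ge\inf_{Y_i}v(f)$ for all
$f\in\La$ and $v\in Z$.
\end{itemize}
Clearly (A$_0$) holds with $Z=\X$ and $p=0$. We prove the implications
$(\mathrm A_i)\Rightarrow(\mathrm B_i)\Rightarrow(\mathrm A_{i+1})$, each at
the price of replacing $Z$ by its refinement $Z'$ at $w$.

Assume (A$_i$). Let $f\in\La$, take integers $k>M\ge\max(1,w(\De))$ and
$0<\eta\le\frac12$, and put $\mu=\min(\inf_{Y_i}v(f),M)$. Let $b$ be given by
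Proposition \ref{discroots}, and put $\be=\psi(b)/\psi(\De)$. Part (ii) with
$\de=\frac12$ shows that $v(\be)\ge-n$ on $Z$, so the entries of $t^n\be$ lie
in $\hO(Z)$. At $w$ the sheet $Y_i$ supplies discs of every radius $\de>0$, so
(ii) gives $w(\be)\ge\mu/k-\eta$. As $\mu/k<1$, the definition of $Z'$ gives
$v(\be)\ge\mu/k-\eta$ for all $v\in Z'$. Then (i) gives
$v(\psi f)\ge\mu-k\eta$. The set $Z'$ does not depend on these choices. Letting
$\eta\to0$ and then $M\to\iy$ proves (B$_i$) on $Z'$.

Assume (B$_i$), with $i<l$. Since $t$ and $\De$ have constant valuation on
$Y_i$, the map $\psi$ extends to a morphism $B_{Y_i}\to\hO(Z)$. The formal flow
of the $\vt_j$ is a translation by a tuple of series $\Psi(u)$ with
$\Psi(0)=0$. Their coefficients are rational multiples of $1$ and of the
$\vt^\al m_{jk}$, and so lie in $B_{Y_i}$. Applying $\psi$, we get
$\Psi\in\hO(Z)[[u]]^n$ such that, for $u$ divisible by $t^{1/2}$ and
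$f\in B_{Y_i}$,
\begin{equation}\label{flow}
\iota_{p+\Psi(u)}(f)=\sum\nolimits_\al\psi(\vt^\al f)\,u^\al/\al!.
\end{equation}
Write $f(u)$ for this series over $\hO(Z)$. Then $g(u)=0$. Also
$\vt^\al\De/\De\in B_{Y_i}$, so $\De(u)$ is $\psi(\De)$ times a unit.

Let $e,J$ cut $Y_{i+1}$ from $Y_i$. As $0\in Y_{i+1}$, we have $w(e)=\iy$ and
$w(J)\le\frac1{10}$. So in $\hO(Z')$ the entries of $e(0)$ are divisible by
$t$, and $J(0)$ divides $t^{1/10}$. By Hensel's lemma $e(u)=0$ has a unique
solution $u_0$ which is divisible by $t^{9/10}$ and is zero in the coordinates
not used in $J$. By uniqueness $u_0$ vanishes at $w$. Replace $p$ by
$p+\Psi(u_0)$. At each $v\in Z'$, vary the remaining coordinates of $u_0$ by
$t^{1/2}x$. Hensel's lemma solves $e=0$ over this polydisc, with corrections
divisible by $t^{2/5}$. The valuations of $J$ and $\De$ are constant along the
solution, and equal to $w(J)$ and $w(\De)$. This proves (A$_{i+1}$) on $Z'$.

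Finally, (B$_l$) says that $v(\psi f)\ge w(f)$ for all $f\in\La$, since $v(f)$
is constant on $Y_l$. If $w(f)<\iy$ then
$t^{-\lfloor w(f)\rfloor}\psi(f)$ lies in $\hO(Z)$, and has valuation $<1$ at
$w$. So $v(\psi f)=w(f)$ on $Z'$. We have refined at most $2n+2$ times, so
Proposition \ref{refine} bounds the cost.
\end{proof}

\subsection{Vanishing of $F$}

The next lemma says that $F(\La)$ is constant along $\mathbb D$, as for a
crystal.

\begin{lem}\label{crystal}
Let\/ $\phi:\La\to V$ be a morphism to a complete valuation ring with real
value group, with\/ $v(t)=1$. For rational\/ $a>0$ define
$\hat\phi:\La\to V\an\xi$ by $f\mapsto\hat f(t^a\xi)$. Let\/ $\Xi$ be the
exterior $\Q$-algebra on $n$ generators of degree $1$. Then there is an
isomorphism of complexes of\/ $V\an\xi$-modules
\[
\bigl(F(\La)\ot_{\hat\phi}V\an\xi/t^N\bigr)\ot_\Q\Xi\cong
\bigl(F(\La)\ot_\phi V/t^N\bigr)\ot_VV[\xi]\ot_\Q\Xi.
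\]
In particular, setting $\xi=0$ in $F(\La)\ot_{\hat\phi}V\an\xi/t^N$ is
surjective on homology.
\end{lem}

\begin{proof}
Let $R$ be the $t$-adic completion of $\La[\xi_1,\ldots,\xi_n]$. By (F2) and
Lemma \ref{compl}, $F(R)/t^N\cong F(\La)\ot_\La R\ot_\Q\Xi/t^N$. The formula
$f\mapsto\sum\pd^\al f\,(t^a\xi)^\al/\al!$ extends to an endomorphism $\si$ of
$R$ fixing $\xi$. It induces the identity on the graded ring of the $t^a$-adic
filtration, so it is an automorphism. Let $\phi_R:R\to V\an\xi$ apply $\phi$ to
coefficients. By functoriality, the base changes of $F(R)$ along $\phi_R$ and
$\phi_R\circ\si$ are isomorphic. This is the isomorphism claimed. The last
statement is clear for its right hand side, and passes to direct summands.
\end{proof}

\begin{thm}\label{bound}
For each\/ $j$ there exists $C=C(n,j)$ such that\/ $t^C$ annihilates
$H_j(F(\La)\ot_\phi V/t^N)$ for every point\/ $\phi:\La\to V$ and every $N$.
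\end{thm}

\begin{proof}
Choose $p_0\in Y_l$, and $a>0$ with $p_0\in t^aV^n$. Specializing Lemma
\ref{crystal} at $\xi=p_0/t^a$ shows that the group for $\phi$ in degree $j$ is
a summand of a sum of the groups for $\phi_{p_0}$ in degrees $j-n,\ldots,j$. So
we may assume that $0\in Y_l$.

Take $Z,p,\psi$ from Proposition \ref{proj}. Let $V_0\subseteq V$ be the
completed valuation ring of the fraction field of $\phi(\La)$. As
$v\circ\psi=w$ throughout $Z$, the map $\psi$ kills $\ker\phi$ and factors
through a morphism $V_0\to\hO(Z)$. Extend this to $V_0\an\xi$ by
$\xi\mapsto-p/\psi(t^{1/2})$. Since $\iota$ is the translate of $\psi$ by $-p$,
we obtain a factorization
\[
\iota:\La\xrightarrow{\ \hat\phi\ }V_0\an\xi\longrightarrow\hO(Z),
\]
where $\hat\phi$ is as in Lemma \ref{crystal} with $a=\frac12$. Evaluating at
$w$ restricts to the inclusion $V_0\to V$ and sends $\xi$ to 0.

As $V$ is flat over $V_0$, it suffices to kill the image over $V$ of each class
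$y\in H_j(F(\La)\ot V_0/t^N)$. By Lemma \ref{crystal}, $y$ lifts to
$F(\La)\ot V_0\an\xi/t^N$. Let $y'$ be the image of this lift in
$H_j(F(\La)\ot\hO(Z)/t^N)$. By (F1) and Lemma \ref{compl} we have
$F(V_0\an\xi)/t^N=0$. So $y'$ dies in $F(\hO(Z))/t^N$, and Proposition
\ref{kernel} gives $t^Cy'=0$. Evaluating at $w$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
We show that $F(A)=0$ for $A=A_{n-1}$. Let $A\to V$ be any morphism, with $V$
nontrivially valued and as in the definition of a point. Given
$0\ne a\in\m$ and $N\ge1$, send $t$ to an $N^{\rm th}$ root of $a$, choose its
rational powers, and rescale $v$. This gives a point. By (F2), $F(A)\ot V$ is a
summand of $F(\La)\ot_\La V$. So $a^{C/N}$ annihilates $H_j(F(A)\ot V/a)$, by
Theorem \ref{bound}. As $N$ is arbitrary,
\begin{equation}\label{almost}
\m\ \text{ kills }\ F(A)\ot V/a\quad\text{for all $0\ne a\in\m$.}
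\end{equation}
If $k$ is a field over $A$, take $V$ containing $k$. Then the homology of
$F(A)\ot V/a$ is free over $V/a$, so \eqref{almost} forces $F(A)\ot k=0$.

Now let $W$ be any valuation ring over $A$, and $H=H_j(F(A)\ot W)$. As $W$ has
weak dimension $\le1$, the ordinary tensor product of $H$ with each residue
field of $W$ is zero. In particular $H$ is torsion. Suppose $0\ne y\in H$, and
localize $W$ at the radical of the annihilator of $y$. Then $y=\pi y'$ for some
non-unit $\pi\ne0$. The annihilator of $y'$ contains a power $a$ of $\pi$, and
lies in $\pi W$.

Localize further at the radical of $\pi W$. This preserves both properties, and
now $W/a$ is a quotient of the rank one valuation ring $W/\bigcap_i\pi^iW$.
Extend that to a ring $V$ as above, so that $V/a$ is faithfully flat over
$W/a$. The class $y'$ lifts to $H_{j+1}(F(A)\ot W/a)$. The image of the lift in
$H_{j+1}(F(A)\ot V/a)$ has annihilator in $\pi V\ne\m$, contradicting
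\eqref{almost}.

Hence $F(A)\ot W=0$ for all valuation rings $W$. Theorem \ref{detect} for $A$,
with $b=1$, gives $F(A)=0$. This proves Theorem \ref{torus}, and so Theorem
\ref{main}.
\end{proof}

\end{document}
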